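# Quantisation commutes with reduction for non-admissible restrictions of discrete series

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\pi$ be a discrete series representation of a real reductive group, and $\sigma$ a discrete series representation of a reductive subgroup $H$. We prove that the multiplicity of $\sigma$ in $\pi|_H$ is the quantisation of the reduced space of the two coadjoint orbits. The subgroup may be noncompact, the moment map need not be proper, the restriction may have continuous spectrum, and the multiplicity may be infinite. We also give a closed formula for the multiplicity, show that the unitary, smooth and algebraic multiplicities coincide, and show that all higher Ext groups vanish.

## 1. Introduction

A *group* will be a connected closed subgroup of some $GL_n(\mathbb R)$ that is stable under transposition and has compact centre. Let $H\subset G_1$ be two groups in the same $GL_n(\mathbb R)$, with maximal compact subgroups $L\subset K_1$. Let $p:\mathfrak g_1^*\to\mathfrak h^*$ be the projection. We assume that $\mathfrak h$ contains no nonzero ideal of $\mathfrak g_1$. This is harmless: up to finite covers, a common ideal splits off both groups and is handled by Schur's lemma.

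Let $\pi$ and $\sigma$ be discrete series representations of $G_1$ and $H$. Let $\mathcal O_\pi$ and $\mathcal O_\sigma$ be the coadjoint orbits of their Harish-Chandra parameters. The orbit method predicts that
$$m(\pi,\sigma)=\dim\operatorname{Hom}_H(\sigma,\pi)\in\{0,1,2,\dots,\infty\}$$
is obtained by quantising the reduced space
$$X=\big(\mathcal O_\pi\cap p^{-1}(\mathcal O_\sigma)\big)/H .$$

### Previous results

For compact $G_1$ this principle goes back to Guillemin and Sternberg [GS]. Paradan [P1] proved it for $H=K_1$. Duflo and Vergne [DVe] proved it for compact $H$ when $p|_{\mathcal O_\pi}$ is proper. Hochs, Song and Yu [HSY] extended the case of compact $H$ to all tempered $\pi$.

The strongest result I know for noncompact $H$ is due to Paradan [P2]: if $\pi|_H$ is *admissible*, then $m(\pi,\sigma)$ is the $\mathrm{Spin}^c$ index of $X$. Admissibility, in Kobayashi's sense [Ko], means that $\pi|_H$ is a discrete sum with finite multiplicities. It is equivalent to properness of $p|_{\mathcal O_\pi}$ [DVa].

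Without admissibility, the known results concern special pairs. Ørsted–Vargas [OV] and Harris–He–Ólafsson [HHO] prove finiteness of multiplicities for certain symmetric pairs, and [HHO] asks for a general finiteness criterion. For Gan–Gross–Prasad pairs there are, among others, the exact results of He [He] and Beuzart-Plessis [BP], and the asymptotic orbit method of Nelson and Venkatesh [NV].

### New results

We remove the admissibility hypothesis, for all pairs and all parameters.

**Theorem A.** *The space $X$ is naturally a normal quasi-projective complex variety, possibly empty or disconnected. It carries an explicit coherent sheaf $\mathcal S$ of rank at most one such that*
$$m(\pi,\sigma)=\dim H^0(X,\mathcal S),\qquad H^i(X,\mathcal S)=0\quad(i>0).$$
*If $\mathcal O_\sigma$ consists of regular values of $p|_{\mathcal O_\pi}$, then $X$ is an orbifold, its reduced symplectic form is Kähler, and $\mathcal S$ is the prequantum line bundle twisted by half-forms. If in addition $X$ is compact, then $m(\pi,\sigma)$ is the index of the $\mathrm{Spin}^c$ Dirac operator on $X$.*

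Cohomology here is algebraic. At singular values one may also shift to nearby regular values; see Theorem 2.1.

**Corollary.** *If $\sigma$ occurs in $\pi|_H$, then $\mathcal O_\sigma\subset p(\mathcal O_\pi)$. The multiplicity is infinite if and only if $\mathcal S$ has a nonzero section on a noncompact component of $X$.*

Write $\pi^\infty,\sigma^\infty$ for the spaces of smooth vectors, and $\pi_{K_1},\sigma_L$ for the Harish-Chandra modules.

**Theorem B.** *As elements of $\{0,1,\dots,\infty\}$,*
$$m(\pi,\sigma)=\dim\operatorname{Hom}_H(\pi^\infty,\sigma^\infty)=\dim\operatorname{Hom}_{\mathfrak h,L}(\pi_{K_1},\sigma_L).$$
*Moreover $\operatorname{Ext}^i_{\mathfrak h,L}(\pi_{K_1},\sigma_L)=0$ for $i>0$.*

The last assertion is an analogue, for arbitrary real pairs, of Prasad's Ext-vanishing conjecture [Pr]. See [Ch] for $p$-adic Gan–Gross–Prasad pairs and [WZ] for archimedean general linear groups.

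For the closed formula, let $\Delta_c^+$ and $\Delta_n^+$ be the compact and noncompact roots that are positive on the Harish-Chandra parameter of $\pi$. Let $\Lambda$ be the highest weight of the lowest $K_1$-type. For $0\le q<1$, let $\chi^\pi_q$ be the continuous class function on $K_1$ given on the maximal torus by
$$\chi_q^\pi=\sum_{w\in W_{K_1}}w\left(\frac{e^{\Lambda}}{\prod_{\alpha\in\Delta_c^+}(1-e^{-\alpha})\prod_{\alpha\in\Delta_n^+}(1-qe^{\alpha})}\right).$$
Define $\chi^\sigma_q$ on $L$ in the same way.

**Theorem C.** *With normalised Haar measure on $L$,*
$$m(\pi,\sigma)=\lim_{q\uparrow1}\int_L\chi_q^\pi(l)\,\overline{\chi_q^\sigma(l)}\,\det\big(1-q\operatorname{Ad}(l)|_{\mathfrak h/\mathfrak l}\big)\,dl .$$
*The integral is a power series in $q$ with nonnegative integer coefficients.*

For $H=K_1$ this is Blattner's formula. We do not determine the continuous part of $\pi|_H$.

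### Method

Section 3 computes the algebraic multiplicity by a Koszul complex and Teleman's quantisation theorem [Te]. Related weight inequalities appear in [MN] and [PV].

Section 4 identifies the resulting quotient variety with $X$. It uses Kronheimer's hyperkähler metric, in the manner of Vergne [Ve].

Sections 5 and 6 contain the main step, which is to show that the unitary and algebraic multiplicities agree. Coherent states, used in the spirit of [NV], show that the two agree to leading order as the parameter grows. Translation operators then show that any discrepancy at the original parameter would produce a discrepancy of leading order.

## 2. The general theorem

### 2.1 Setting

Let $G$ be a group with Cartan involution $\theta$, Cartan decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak p$, and a compact Cartan subgroup $T\subset K$. Then $\theta=\operatorname{Ad}(t_0)$ for some $t_0\in T$ that is central in $K$. Let $U\subset G_{\mathbb C}$ be the compact form. Norms on Lie algebras and their duals come from the trace form and $\theta$.

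Let $H\subset G$ be a subgroup, with Cartan decomposition $\mathfrak h=\mathfrak l\oplus\mathfrak s$. For $\beta\in i\mathfrak l\oplus\mathfrak s$, let $|E|_\beta$ be the sum of the absolute values of the eigenvalues of $\beta$ on a representation $E$. We assume that
$$\epsilon:=\tfrac14\min_{|\beta|=1}\big(|\mathfrak g|_\beta-2|\mathfrak h|_\beta\big)>0.\tag{2.1}$$
This is the strict form of the temperedness condition of Benoist and Kobayashi [BK].

Condition (2.1) holds for the diagonal $H\subset G=G_1\times H$. Indeed, in that case $|\mathfrak g|_\beta-2|\mathfrak h|_\beta=|\mathfrak g_1/\mathfrak h|_\beta$, and the kernel of the action of $\mathfrak h$ on $\mathfrak g_1/\mathfrak h$ is an ideal of $\mathfrak g_1$.

Let $\Xi$ be the Harish-Chandra function of $G$, and let $\Omega\ge0$ be the Casimir operator of $K$. Summing the estimate of [CHH] over $K$-types gives constants $c,r$ such that
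$$|\langle\Pi(g)u,v\rangle|\le c\,\Xi(g)\,\|(1+\Omega)^ru\|\,\|(1+\Omega)^rv\|\tag{2.2}$$
for all tempered representations $\Pi$ and all smooth vectors $u,v$. For $\beta\in\mathfrak s$, the value $\Xi(e^\beta)$ is at most a polynomial times $e^{-|\mathfrak g|_\beta/4}$. The Haar density of $H$ in Cartan coordinates is $O(e^{|\mathfrak h|_\beta/2})$. So (2.1) gives
$$\Xi^{1-\eta}|_H\in L^1(H)\quad\text{for small }\eta\geq 0.\tag{2.3}$$

Fix an open Weyl chamber $\mathcal C\subset i\mathfrak t^*$, with positive roots $\Delta^+=\Delta_c^+\sqcup\Delta_n^+$ and half-sums $\rho=\rho_c+\rho_n$. We extend elements of $i\mathfrak t^*$ by zero on the root spaces. For $\gamma\in\mathcal C$, put $\xi_\gamma=-i\gamma\in\mathfrak g^*$ and $\mathcal O_\gamma=G\xi_\gamma\cong G/T$.

Call $\gamma$ *generic* if $0$ is a regular value of $\mathcal O_\gamma\to\mathfrak h^*$. Equivalently, $H$ acts on $\mathcal O_\gamma\cap\mathfrak h^\perp$ with finite stabilisers. The non-generic $\gamma$ are the critical values of the semialgebraic map $g\xi_\gamma\mapsto\gamma$, defined on an open subset of $\mathfrak h^\perp$. They form a nowhere dense set by Sard's theorem, so the rational generic points are dense in $\mathcal C$.

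Let $\Pi$ be the discrete series with Harish-Chandra parameter $\lambda\in\mathcal C$, and let $V$ be its Harish-Chandra module. Put
$$\Lambda=\lambda+\rho_n-\rho_c,\qquad M=V/\mathfrak hV=H_0(\mathfrak h,L;V).$$
By (2.2) and (2.3),
$$Q(u,v)=\int_H\langle\Pi(h)u,v\rangle\,dh$$
is a continuous Hermitian form on the smooth vectors. It is $H$-invariant in each variable, so it descends to $M$.

### 2.2 The filtration of $V$

Let $\mathcal B=G_{\mathbb C}/B$, where $B$ corresponds to the negative roots. Let $\mathcal L_\nu=G_{\mathbb C}\times_B\mathbb C_\nu$; we use the same symbol for its pullbacks. Let $z:T^*\mathcal B\to\mathfrak g_{\mathbb C}^*$ be the moment map, and write $z_A=z(A)$ for $A\in\mathfrak g_{\mathbb C}$.

The closed orbit $Z=K/T\subset\mathcal B$ has conormal bundle
$$Y=\{(b,z)\in T^*\mathcal B:\ b\in Z,\ z|_{\mathfrak k}=0\}.$$
This is a connected component of the fixed set of the involution $\iota(b,z)=(t_0b,-\theta z)$. The $T$-weights on the tangent space of $Y$ at $o=(eB,0)$ are $\Delta_c^+\cup(-\Delta_n^+)$. Hence
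$$K_Y=\mathcal L_{2\rho_n-2\rho_c},\qquad \mathcal L_\Lambda^2=\mathcal L_{2\lambda}\otimes K_Y.\tag{2.4}$$

The map $z$ is projective, and $\mathcal L_\Lambda\otimes K_Y^{-1}=\mathcal L_{\lambda-\rho+2\rho_c}$ is relatively ample on $Y$. The relative Kodaira vanishing theorem gives
$$H^i(Y,\mathcal L_\Lambda)=0\quad(i>0).\tag{2.5}$$
The same theorem gives $H^i(T^*\mathcal B,\mathcal L_\nu)=0$ for $i>0$ and integral $\nu\in\mathcal C$.

We use the Beilinson–Bernstein realisation of the discrete series [HMSW]: $V$ is the space of global sections of the local cohomology sheaf $\mathcal H^{\operatorname{codim}Z}_Z(\mathcal L_{\lambda-\rho})$. Let $F_nV$ consist of the sections killed by the $(n+1)$-st power of the ideal of $Z$. The graded pieces of the sheaf are $\operatorname{Sym}^n(\nu_Z)\otimes\mathcal L_\Lambda$, where $\nu_Z$ is the normal bundle. So (2.5) gives
$$\operatorname{gr}V=H^0(Y,\mathcal L_\Lambda),\tag{2.6}$$
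graded by degree along the fibres.

The filtration is $K$-stable, and $F_0V$ is the lowest $K$-type. A differential operator of order $j$ between line bundles on $\mathcal B$ acts on local cohomology and raises the filtration by at most $j$. On $\operatorname{gr}$ it acts by multiplication by its symbol. In particular, $A\in\mathfrak p$ acts by $z_A$. We give $M$ the quotient filtration.

### 2.3 Statement

Put
$$N=\{y\in Y: z_A(y)=0\text{ for all }A\in\mathfrak s\}.$$
For rational $\gamma\in\mathcal C$, let $Y^{ss}$ and $N^{ss}$ be the semistable loci for $L_{\mathbb C}$ and the linearisation $\mathcal L_\gamma$. They depend only on the ray through $\gamma$. Let
$$X_\gamma=N^{ss}/\!/L_{\mathbb C}.$$
This variety is projective over an affine variety. Let $\mathcal S$ be the sheaf on $X_\gamma$ of $L$-invariant sections of $\mathcal L_\Lambda|_{N^{ss}}$.

**Theorem 2.1.** *Assume (2.1). Let $\gamma\in\mathcal C$ be rational with $|\gamma-\lambda|\le\epsilon$; for example, $\gamma=\lambda$.*

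1. *The variety $N^{ss}$ is smooth, and $X_\gamma$ is homeomorphic to $(\mathcal O_\gamma\cap\mathfrak h^\perp)/H$. For generic $\gamma$ this is an isomorphism of orbifolds, and the reduced symplectic form is Kähler.*
2. *For $i>0$ we have $H_i(\mathfrak h,L;V)=0$ and $H^i(X_\gamma,\mathcal S)=0$. Restriction of sections induces an isomorphism $\operatorname{gr}M\cong H^0(X_\gamma,\mathcal S)$.*
3. *The form $Q$ is nondegenerate on $M$.*

## 3. The coinvariants

Give $T^*\mathcal B\subset\mathcal B\times\mathfrak g^*_{\mathbb C}$ the product of the homogeneous Kähler metric defined by $\gamma$ and the flat metric. Its moment map has components
$$\Phi^0_\beta(uB,z)=(u\gamma)(\beta)-\tfrac12\langle\beta z,z\rangle,\qquad u\in U,\quad \beta\in i\mathfrak k\oplus\mathfrak p.$$
The gradient of $\Phi^0_\beta$ is minus the vector field generated by $\beta$.

Recall that a point is *polystable* if its orbit is a closed subset of the semistable locus. By the Kempf–Ness theorem, this holds exactly when the orbit meets the zero set of the moment map. At a zero, the complex stabiliser is the complexification of the compact stabiliser [Ki, Sj].

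**Lemma 3.1.** *If $y\in Y$ is $L_{\mathbb C}$-polystable, then it is $H_{\mathbb C}$-polystable in $T^*\mathcal B$, and its stabiliser in $\mathfrak h_{\mathbb C}$ lies in $\mathfrak l_{\mathbb C}$. The map $z|_{\mathfrak s}:Y^{ss}\to\mathfrak s_{\mathbb C}^*$ is a submersion.*

*Proof.* We may assume that $\Phi^0_\beta(y)=0$ for $\beta\in i\mathfrak l$. For $\beta\in\mathfrak p$, the function $\Phi^0_\beta$ vanishes on all of $Y$. Thus $y$ is a zero of the moment map for the compact form of $H$. An element of $\mathfrak u$ fixing $\kappa B$, with $\kappa\in K$, lies in $\operatorname{Ad}(\kappa)\mathfrak t\subset\mathfrak k$. This proves the first assertion.

Suppose that $A\in\mathfrak s_{\mathbb C}$ and that $dz_A$ vanishes on $T_yY$. Since $z_A$ is $\iota$-invariant, $dz_A$ also vanishes on the $(-1)$-eigenspace of $\iota$. So the Hamiltonian vector field of $z_A$ on $T^*\mathcal B$ vanishes at $y$. This means that $A$ fixes $y$, whence $A=0$.

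The critical set of $z|_{\mathfrak s}$ in $Y$ is therefore closed, $L_{\mathbb C}$-invariant, and free of polystable points. Hence it misses $Y^{ss}$. ∎

We use Teleman's theorem in the following form ([Te, §§1–2]; see also [HL]). The unstable locus of $Y$ is a finite union of smooth strata $S=L_{\mathbb C}\times_{P_\beta}S^+$. Here:

- $\beta\in i\mathfrak l$ generates a one-parameter subgroup, and $P_\beta$ is the parabolic subgroup of nonnegative $\beta$-weights;
- $S^+$ is the set of points that flow under $e^{-t\beta}$ into an open subset $S^0$ of the fixed locus $Y^\beta$;
- $\beta$ has negative weight on $\mathcal L_\gamma|_{S^0}$.

Along $S^0$, the normal bundle of $S$ is $\nu_S=(TY)^{<0}/\mathfrak l_{\mathbb C}^{<0}$. Let $\mathcal E$ be an equivariant vector bundle such that, for every stratum, all $\beta$-weights of $(\mathcal E\otimes\det\nu_S)|_{S^0}$ are negative. The theorem says that restriction is then an isomorphism
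$$H^*(Y,\mathcal E)^L\cong H^*(Y^{ss},\mathcal E)^L.\tag{3.1}$$

**Lemma 3.2.** *The isomorphism (3.1) holds for $\mathcal E=\bigwedge^j\mathfrak s_{\mathbb C}\otimes\mathcal L_\Lambda$ and every $j$.*

*Proof.* Weights are constant on components of $Y^\beta$. By scaling the fibres, we may compute them at a point $y=(\kappa B,0)$. There $|T_yY|_\beta=\frac12|\mathfrak g|_\beta$.

By (2.4), the weight on $\mathcal L_\Lambda$ is $(\kappa\lambda)(\beta)-\frac12\operatorname{tr}(\beta|T_yY)$. The weight on $\det\nu_S$ is $\operatorname{tr}(\beta|(T_yY)^{<0})+\frac12|\mathfrak l|_\beta$. The weights on $\bigwedge^j\mathfrak s_{\mathbb C}$ are at most $\frac12|\mathfrak s|_\beta$. The total is therefore at most
$$(\kappa\lambda)(\beta)-\tfrac14|\mathfrak g|_\beta+\tfrac12|\mathfrak h|_\beta\ \le\ (\kappa\lambda)(\beta)-\epsilon|\beta|\ \le\ (\kappa\gamma)(\beta)\ <\ 0.\qquad∎$$

*Proof of Theorem 2.1(2).* Let $\mathcal K$ be the Koszul complex of $z|_{\mathfrak s}$ on $Y$, with $\bigwedge^j\mathfrak s_{\mathbb C}\otimes\mathcal L_\Lambda$ in degree $-j$. By Lemma 3.1, its restriction to $Y^{ss}$ resolves $\mathcal L_\Lambda|_{N^{ss}}$. By (2.5), (2.6) and Lemma 3.2,
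$$\big(\textstyle\bigwedge^\bullet\mathfrak s_{\mathbb C}\otimes\operatorname{gr}V\big)^L\simeq R\Gamma(Y,\mathcal K)^L\simeq R\Gamma(Y^{ss},\mathcal K)^L\simeq R\Gamma(X_\gamma,\mathcal S).\tag{3.2}$$
The left side lies in degrees $\le0$ and the right side in degrees $\ge0$. So both have cohomology only in degree $0$.

The left side is the associated graded of the complex $(\bigwedge^\bullet\mathfrak s_{\mathbb C}\otimes V)^L$ that computes $H_\bullet(\mathfrak h,L;V)$, with $\mathfrak s$ placed in filtration degree one. The filtration is exhaustive and bounded below. Hence the higher homology vanishes, and $\operatorname{gr}M$ is the degree zero cohomology of (3.2). ∎

## 4. The reduced space

**Proposition 4.1.** *There is a $K$-equivariant diffeomorphism $y\mapsto\xi(y)$ from $Y$ onto $\mathcal O_\gamma$ such that*
$$\xi(o)=\xi_\gamma,\qquad \xi(y)(A)=\operatorname{Re}z_A(y)\quad(A\in\mathfrak p).$$
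*With a suitable sign convention, the Kirillov–Kostant form $\omega$ becomes a Kähler form on $Y$ that is invariant under rotation of the fibres.*

*Proof.* The centre of $\mathfrak g$ only translates the orbit, so assume that $\mathfrak g$ is semisimple. Identify $\mathfrak g^*$ with $\mathfrak g$. Let $\mathcal M$ be the space of $\mathfrak u$-valued solutions $(T_1,T_2,T_3)$ of Nahm's equations on $[0,\infty)$ whose limit is $U$-conjugate to $(\xi_\gamma,0,0)$. We use the following results of Kronheimer [Kr] and Biquard [Bq]; see [Bi, §2.2] for an account.

- $\mathcal M$ is hyperkähler. Both $U$ and the rotations of $T_2+iT_3$ preserve the metric and the first Kähler form $\omega_1$.
- In its first complex structure, $\mathcal M$ is equivariantly biholomorphic to $T^*\mathcal B$, with $z=T_2(0)+iT_3(0)$. We choose the sign in Nahm's equations so that the constant solution corresponds to $o$.
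- The map $\xi=T_1(0)+iT_3(0)$ is a diffeomorphism onto $G_{\mathbb C}\xi_\gamma$. It identifies $\pm\omega_1$ with the real part of the complex Kirillov–Kostant form.

Since $z$ is generically injective on $T^*\mathcal B$, the rotations act by scalar multiplication on the fibres.

The involution $(T_1,T_2,T_3)\mapsto(\theta T_1,-\theta T_2,-\theta T_3)$ acts as $\iota$ on $T^*\mathcal B$. On $G_{\mathbb C}\xi_\gamma$ it acts as conjugation with respect to $\mathfrak g$. So the component of its fixed set through the constant solution is both $Y$ and $\mathcal O_\gamma$. On this component $T_1\in\mathfrak k$ and $T_2,T_3\in i\mathfrak p$. Thus the $\mathfrak p$-part of $\xi$ is $iT_3(0)=\operatorname{Re}z$. ∎

We now identify $Y$ with $\mathcal O_\gamma$. For $\beta\in i\mathfrak k$, put $\Phi_\beta=i\xi(\beta)$. These functions are the components of the moment map, so $\operatorname{grad}\Phi_\beta=\pm\beta_Y$, where $\beta_Y$ is the generating vector field.

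The sign is negative, as it is for $\Phi^0$. To see this, take $\beta$ dominant and regular. The Hessian of $\Phi_\beta$ at $o$ is negative on the compact root planes and positive on the noncompact ones, while the weights of $\beta$ on these planes have the opposite signs. Note also that $\Phi=\Phi^0$ on $Z$.

Since $Y$ is simply connected, rotation of the fibres has a Hamiltonian $f$. We normalise it so that $f|_Z=0$ and $\operatorname{grad}f$ is the Euler vector field. Then $f$ is nonnegative and $K$-invariant.

**Lemma 4.2.** *The function $\tilde f(Kg)=f(g\xi_\gamma)$ on the symmetric space $K\backslash G$ is proper and has positive definite Hessian. It satisfies*
$$|d\tilde f|(Kg)=\big|(g\xi_\gamma)|_{\mathfrak p}\big|.\tag{4.1}$$

*Proof.* For $A\in\mathfrak p$, the vector field $A_{\mathcal O}$ on the orbit is the Hamiltonian field of $\pm\operatorname{Re}z_A$. Since $z_A$ is holomorphic, $A_{\mathcal O}=\pm\operatorname{grad}\operatorname{Im}z_A$. Since $z_A$ is linear on the fibres, it follows that
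$$A_{\mathcal O}f=\pm\operatorname{Im}z_A,\qquad A_{\mathcal O}^2f=|A_{\mathcal O}|^2.\tag{4.2}$$
The last expression is positive for $A\neq0$, because the stabilisers in $G$ are compact.

The geodesics of $K\backslash G$ are the curves $Ke^{tA}g$. So $\tilde f$ has positive definite Hessian. It attains its minimum, and is therefore proper.

Finally, $z$ is nilpotent, hence isotropic for the trace form. Thus $|\operatorname{Im}z|=|\operatorname{Re}z|$, which gives (4.1). ∎

Write $\Phi_L$ and $\Phi_L^0$ for the restrictions of the two moment maps to $i\mathfrak l$.

**Lemma 4.3.** *An $L_{\mathbb C}$-orbit in $Y$ meets $\Phi_L^{-1}(0)$ if and only if it meets $(\Phi^0_L)^{-1}(0)$.*

*Proof.* For both metrics, the Hamiltonian of the rotation is proper: it is $f$ for one and $\frac12|z|^2$ for the other. We first show that the monotone limit
$$w(y,\beta)=\lim_{t\to\infty}\Phi_\beta(e^{-t\beta}y),\qquad\beta\in i\mathfrak l,$$
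is the same for both. The next two paragraphs apply to either metric.

If $e^{-t\beta}z(y)$ stays bounded, then $e^{-t\beta}y$ converges to a $\beta$-fixed point $(b,z_0)$. The function $\Phi_\beta$ is constant on the line of fixed points $(b,sz_0)$. So $w(y,\beta)=\Phi_\beta(b,0)$.

Otherwise $|e^{-t\beta}z(y)|\asymp e^{2at}$ for some $a>0$. Let $\varphi(t,s)$ be a function on $\mathbb R^2$ with gradient $(\Phi_\beta,f)(e^s\cdot e^{-t\beta}y)$, where $e^s$ scales the fibres. Such a function exists and is convex, since the Jacobian of this pair of functions is a Gram matrix. Hence
$$\varphi(t,0)\ge\varphi(t,-at)+at\,f(e^{-at}\cdot e^{-t\beta}y).$$
The first term on the right is bounded below by an affine function of $t$. In the second term, $f\to\infty$ by properness. So $\varphi(t,0)/t\to\infty$, and $w(y,\beta)=\infty$.

Now let $y$ be a zero of one of the two moment maps. Then $w(y,\beta)\ge0$, with equality exactly when $\beta$ fixes $y$. The identity component $T'$ of $L_y$ is a torus. Let $L'$ be its centraliser in $L$.

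Consider the Kempf–Ness function of $y$ on $L'\backslash L'_{\mathbb C}$ for the other metric. It is convex, with asymptotic slopes $w(y,\beta)$. It is therefore invariant under $T'_{\mathbb C}$ and proper modulo $T'_{\mathbb C}$. A minimum gives a point $y'\in L'_{\mathbb C}y$ at which the other moment map vanishes on $i\mathfrak l'$. Its value at $y'$ is fixed by $T'$, so it vanishes on all of $i\mathfrak l$. ∎

*Proof of Theorem 2.1(1).* Smoothness of $N^{ss}$ follows from Lemma 3.1.

By Lemma 4.2, the function $Lh\mapsto f(h\xi)$ on $L\backslash H$ has a unique critical point, which is nondegenerate. By (4.2), the action map is therefore a diffeomorphism
$$H\times_L\{\operatorname{Im}z|_{\mathfrak s}=0\}\to\mathcal O_\gamma.$$
Imposing the condition $\xi|_{\mathfrak h}=0$ gives
$$(\mathcal O_\gamma\cap\mathfrak h^\perp)/H=\big(N\cap\Phi_L^{-1}(0)\big)/L,\tag{4.3}$$
with the same stabilisers on both sides.

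By Lemma 4.3, $N\cap\Phi_L^{-1}(0)$ lies in $N^{ss}$ and meets exactly its closed orbits. The Kähler quotient theorem [HeL] identifies the zero level modulo $L$ with the categorical quotient of the set of points whose orbit closures meet that level. So the right side of (4.3) is $N^{ss}/\!/L_{\mathbb C}$. For generic $\gamma$ it is an orbifold Kähler reduction, and the symplectic forms on both sides of (4.3) are induced by $\omega$. ∎

## 5. Coherent states

In Sections 5 and 6 we fix a rational generic $\gamma$ with $|\gamma-\lambda|\le\epsilon$. Write $X=X_\gamma$. If $X$ is empty then $M=0$ and Theorem 2.1(3) is trivial, so assume that it is not. Its complex dimension is $d=|\Delta^+|-\dim H$. Through the right side of (4.3), $f$ descends to a proper function on $X$.

Let $X^+$ be the union of the components of $X$ whose generic stabiliser acts trivially on $\mathcal L_\Lambda$. Put
$$v(C)=\int_{X^+\cap\{f<C\}}\omega^d/d!\,.$$
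The integral is taken over the principal stratum, with no weighting by stabilisers.

Let $k$ run through positive integers that are sufficiently divisible, so that $k\gamma$ is integral and the stabilisers of points of $N^{ss}$ act trivially on $\mathcal L_{k\gamma}$. Put $\lambda_k=\lambda+k\gamma$, and let $\Pi_k,V_k,M_k,Q_k,\Lambda_k$ be the corresponding objects. Since $|\lambda_k-(k+1)\gamma|\le\epsilon$, Theorem 2.1(2) gives
$$\operatorname{gr}M_k=H^0(N^{ss},\mathcal L_{\Lambda+k\gamma})^L.\tag{5.1}$$

The goal of this section is the following estimate.

**Proposition 5.1.** *For every positive integer $C$,*
$$\operatorname{rank}\big(Q_k|_{F_{kC}V_k}\big)\ge(k/2\pi)^d\,v(C)-o(k^d).$$

Let $v_k$ be a unit highest weight vector in $F_0V_k$. Put
$$\psi_g=\Pi_k(g)v_k,\qquad\phi_k(g)=\langle\psi_g,v_k\rangle,\qquad\hat A=k^{-1/2}\big(\Pi_k(A)-k\gamma(A)\big).$$
Define $P\ge0$ by $P^2=-\sum\Pi_k(A_i)^2$, where $A_i$ runs over an orthonormal basis of $\mathfrak p$. The Casimir eigenvalue of $\Pi_k$ gives
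$$P^2=\Omega-|\lambda_k|^2+|\rho|^2.\tag{5.2}$$

Let $\mathfrak w$ be the sum of the root spaces for $\Delta_c^+\cup(-\Delta_n^+)$. It defines a complex structure on $\mathfrak g/\mathfrak t$ compatible with $\omega$, and hence a $G$-invariant almost Kähler metric $\|\cdot\|_\gamma$ on $\mathcal O_\gamma$. This is not the metric of Section 4.

**Lemma 5.2.**

*(a) $\|\hat A_1\cdots\hat A_jv_k\|\le c_j|A_1|\cdots|A_j|$, with $c_j$ independent of $k$.*

*(b) $\langle e^{\hat A}v_k,v_k\rangle\to\exp(-\|A\xi_\gamma\|_\gamma^2/4)$, locally uniformly in $A\in\mathfrak g$.*

*(c) For every $j$ there is a constant $c'_j$ such that, for all $g\in G$,*
$$|\phi_k(g)|\le c'_j\big(1+\sqrt k\,\min\{1,\operatorname{dist}(g\xi_\gamma,\xi_\gamma)\}\big)^{-j}.$$

*Proof.* (a) Let $A_i$ run over an orthonormal basis of $\mathfrak g$. On vectors of $T$-weight $\mu$,
$$-k\sum\hat A_i^2=P^2+\Omega-2k(\gamma,\mu)+k^2|\gamma|^2.$$
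All $T$-weights and $K$-highest weights occurring in $U_j(\mathfrak g)v_k$ lie within a bounded distance of $k\gamma$. By (5.2), the right side is $O_j(k)$ there. So $\|\hat Au\|\le O_j(1)|A|\,\|u\|$ for $u\in U_j(\mathfrak g)v_k$, and (a) follows by induction.

(b) Normalise root vectors so that $\mu([e_\alpha,e_{-\alpha}])=(\mu,\alpha)$ and $e_\alpha^*=\pm e_{-\alpha}$, with the plus sign for compact roots. By (5.2),
$$\sum_{\alpha\in\Delta_n^+}\big(\|e_\alpha v_k\|^2+\|e_{-\alpha}v_k\|^2\big)=\|Pv_k\|^2=2(\lambda_k+\rho,\rho_n).$$
For $\alpha\in\Delta_n^+$ we also have $\|e_\alpha v_k\|^2-\|e_{-\alpha}v_k\|^2=(\Lambda_k,\alpha)$. Subtracting gives
$$\sum_{\alpha\in\Delta_n^+}\|e_{-\alpha}v_k\|^2=2(\rho_c,\rho_n),$$
which is independent of $k$. Hence $\hat Av_k\to0$ for $A\in\mathfrak t_{\mathbb C}\oplus\mathfrak w$. Moreover,
$$[\hat A,\hat A']=\gamma([A,A'])+k^{-1/2}\widehat{[A,A']}.$$

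In a moment $\langle\hat A_1\cdots\hat A_jv_k,v_k\rangle$, move the factors from $\mathfrak t_{\mathbb C}\oplus\mathfrak w$ to the right and those from $\overline{\mathfrak w}$ to the left. Part (a) controls the errors. The moment therefore converges to the corresponding moment of the Fock vacuum annihilated by $\mathfrak w$.

So if $A_k\to A$ in $\mathfrak g$, the spectral measure of $-i\hat A_k$ at $v_k$ converges in moments, and hence weakly, to a centred Gaussian of variance $\frac12\|A\xi_\gamma\|_\gamma^2$. This proves (b).

(c) Put $A'=\operatorname{Ad}(g)^{-1}A$. Then
$$\hat A\,\Pi_k(g)-\Pi_k(g)\hat A'=\sqrt k\,\gamma(A'-A)\,\Pi_k(g).$$
Iterating this identity and using (a), we get $(\sqrt k\,\delta(g))^j|\phi_k(g)|=O_j(1)$, where
$$\delta(g)=\max\{|\gamma(A'-A)|:\ |A|\le 1,\ |A'|\le1\}.$$
On compact sets, $\delta(g)$ is comparable to $\operatorname{dist}(g\xi_\gamma,\xi_\gamma)$. It remains to exclude a sequence $g_n\to\infty$ with $\delta(g_n)\to0$.

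Write $g_n^{-1}=\kappa_n'a_n\kappa_n$ in the Cartan decomposition. After passing to a subsequence, $\kappa_n\to\kappa$, and $\operatorname{Ad}(a_n)\to0$ on the nilradical $\mathfrak n$ of a proper parabolic subalgebra. Taking $A\in\operatorname{Ad}(\kappa_n)^{-1}\mathfrak n$ shows that $\gamma$ vanishes on $\operatorname{Ad}(\kappa)^{-1}\mathfrak n$.

So $\xi_\gamma$, viewed in $\mathfrak t$, lies in a proper parabolic subalgebra $\mathfrak q$. Being $\theta$-fixed, it lies in $\mathfrak q\cap\theta\mathfrak q$, and so commutes with a nonzero element of $\mathfrak p$. This contradicts regularity. ∎

The next lemma links the algebraic filtration to the real orbit. It is an Agmon-type estimate, with (4.1) as the eikonal equation. Equation (4.1) reflects Donaldson's description of Nahm's equations as motion on a symmetric space [Do].

**Lemma 5.3.** *Let $\operatorname{pr}$ be the orthogonal projection onto $F_{kC}V_k$. Let $g$ range over a compact set on which $f(g\xi_\gamma)<C$. Then for every $r$, uniformly in $g$,*
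$$\|(1+\Omega)^r(1-\operatorname{pr})\psi_g\|=O(k^{-\infty}).$$

*Proof.* By Lemma 5.2(a), $\|(1+\Omega)^{2r}\psi_g\|$ grows polynomially in $k$. By Cauchy–Schwarz, it suffices to treat $r=0$.

*Step 1: raising and lowering operators.* Let $E$ act by $n$ on $F_nV_k\ominus F_{n-1}V_k$. It commutes with $K$, and hence with $P$.

An element $A\in\mathfrak p$ raises the filtration by at most one and is skew-Hermitian, so it changes $E$ by at most one. It anticommutes with $t_0$, which by (2.6) acts as a scalar multiple of $(-1)^E$. Thus $A=A^++A^-$, where $A^\pm$ changes $E$ by $\pm1$.

The operator $A^+-A^-$ equals $-i\cdot i^EAi^{-E}$. Therefore
$$\|(A^+-A^-)u\|\le|A|\,\|Pu\|.\tag{5.3}$$

*Step 2: a differential inequality.* Fix $a>0$, and put
$$s=a\,\frac{\log k}{k},\qquad W=e^{s\min(E,kC)}.$$
Then $1\le W\le k^{aC}$. Let $g_t$ be a path with $\dot g_t=A_tg_t$ and $A_t\in\mathfrak p$, and put $u_t=W\psi_{g_t}$. Using $(A^+)^*=-A^-$ and (5.3), we find
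$$\frac d{dt}\|u_t\|^2=2\sinh(s)\,\big\langle(A_t^+-A_t^-)\operatorname{pr}u_t,\operatorname{pr}u_t\big\rangle\le2\sinh(s)\,|A_t|\,\|Pu_t\|\,\|u_t\|.\tag{5.4}$$

*Step 3: localisation of $P$.* Put $b(g)=|(g\xi_\gamma)|_{\mathfrak p}|$. The operator
$$\Pi_k(g)^{-1}\big(k^{-2}P^2-b(g)^2\big)\Pi_k(g)$$
is $k^{-1/2}$ times a quadratic polynomial in the operators $\hat A$, whose coefficients are bounded for $g$ in a compact set. By Lemma 5.2(a),
$$\|(k^{-2}P^2-b(g)^2)^j\psi_g\|=O(k^{-j/2})\quad\text{for every }j.$$
So for fixed $\eta>0$, the component of $P\psi_g$ in the spectral range $P>k(b(g)+\eta)$ is $O(k^{-\infty})$. Since $W$ commutes with $P$ and $1\le W\le k^{aC}$, we get, for large $k$,
$$\|Pu_t\|\le k\,(b(g_t)+2\eta)\,\|u_t\|.\tag{5.5}$$

*Step 4: the path.* Join $Kg$ to the base point of $K\backslash G$ by following the descending gradient line of $\tilde f$ and then a short geodesic. Reverse this path and lift it. We obtain a path as in Step 2 from some $g_0\in K$ to $g$. By (4.1),
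$$\int b(g_t)\,|A_t|\,dt\le C-2c\quad\text{for some }c>0.$$
Nearby endpoints are reached by appending short geodesics. By compactness, we may choose $c$ uniformly and the paths of bounded length.

We have $\|u_0\|=1$, because $\psi_{g_0}\in F_0V_k$. For small $\eta$ and large $k$, (5.4) and (5.5) give $\|W\psi_g\|\le e^{ks(C-c)}$. Thus
$$\|(1-\operatorname{pr})\psi_g\|\le e^{-skC}\|W\psi_g\|\le k^{-ac}.$$
Since $a$ is arbitrary, the lemma follows. ∎

*Proof of Proposition 5.1.* The group $H$ acts properly and locally freely on $\mathcal O_\gamma\cap\mathfrak h^\perp$. Through a point of principal orbit type, with stabiliser $\Gamma$, there is a slice of real dimension $2d$. It is fixed pointwise by $\Gamma$ and maps diffeomorphically onto an open subset of $X$.

Let $\Sigma\subset\{f<C\}$ be a finite union of closed balls in such slices, with disjoint images in $X^+$. Its Liouville volume can be taken arbitrarily close to $v(C)$. Choose $g_x\in G$ smoothly with $g_x\xi_\gamma=x$ for $x\in\Sigma$, and write $\psi_x=\psi_{g_x}$.

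The lines $\mathbb C\psi_g$ form the bundle $G\times_T\mathbb C_{\Lambda_k}$ on $\mathcal O_\gamma$. As a smooth $K$-equivariant bundle it is isomorphic to $\mathcal L_{\Lambda_k}|_Y$, since the two agree on the deformation retract $Z$. By (4.3) and the definition of $X^+$, the stabiliser $\Gamma$ of $x\in\Sigma$ therefore fixes $\psi_x$.

Consider the kernel
$$I_k(x,y)=k^{\dim H/2}\,Q_k(\psi_y,\psi_x)=k^{\dim H/2}\int_H\phi_k(g_x^{-1}hg_y)\,dh.$$

*Decay.* Outside a large compact subset of $H$, the integrand is uniformly $O(k^{-\infty})$ by Lemma 5.2(c). By (2.2), it is also bounded by $\Xi(h)$ times a power of $k$. Interpolating between these bounds and using (2.3), we see that this region contributes $O(k^{-\infty})$.

Pairs $x,y$ in different balls likewise give $O(k^{-\infty})$. For $x,y$ in the same ball and $h$ in a compact set, the slice property gives
$$\operatorname{dist}(hy,x)\ge c\,\big(\operatorname{dist}(h,\Gamma)+\operatorname{dist}(x,y)\big).$$
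Hence, for every $j$,
$$|I_k(x,y)|=O_j\big((1+\sqrt k\operatorname{dist}(x,y))^{-j}\big).\tag{5.6}$$
These bounds justify dominated convergence below.

*Scaling limit.* Let $x$ be an interior point of $\Sigma$. Put $y=x+u/\sqrt k$ in local coordinates, and $h=\exp(A/\sqrt k)$ with $A\in\mathfrak h$. Then
$$g_x^{-1}hg_y=\exp(A'/\sqrt k)\exp(u_k/\sqrt k)\,t_k .$$
Here $A'=\operatorname{Ad}(g_x)^{-1}A$, the element $t_k\in T$ is independent of $A$, and $u_k\in\mathfrak t^\perp$ converges to the vector representing $u$.

We have $\gamma(A')=\gamma(u_k)=0$. We also have $\gamma([A',u_k])\to0$, because $u$ is tangent to the zero level of the moment map, so that $\omega(Ax,u)=0$. The Baker–Campbell–Hausdorff formula and Lemma 5.2(b) now give
$$|I_k(x,x+u/\sqrt k)|\longrightarrow|\Gamma|\int_{\mathfrak h}e^{-\|Ax+u\|_\gamma^2/4}\,dA=c(x)\,e^{-\|u^\perp\|_\gamma^2/4}.$$
Here $u^\perp$ is the component of $u$ orthogonal to $\mathfrak hx$, and $c(x)=\lim I_k(x,x)$ is continuous and positive.

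The orthogonal complement of $\mathfrak hx$ in $(\mathfrak hx)^\omega$ is a complex subspace. The map $u\mapsto u^\perp$ is a symplectic isomorphism from $T_x\Sigma$ onto it. So, for Liouville measure,
$$\int_{T_x\Sigma}e^{-\|u^\perp\|_\gamma^2/2}\,du=(2\pi)^d.$$

*Rank.* By Lemma 5.3, (2.2) and (2.3), replacing each $\psi_x$ by $\operatorname{pr}\psi_x$ changes $I_k$ by $O(k^{-\infty})$. Make this replacement, and let $\mathsf T_k$ be the operator on $L^2(\Sigma)$ with kernel $I_k(x,y)/\sqrt{c(x)c(y)}$. Its rank is at most that of $Q_k|_{F_{kC}V_k}$. By (5.6) and the scaling limit,
$$\operatorname{tr}\mathsf T_k\to\operatorname{vol}\Sigma,\qquad k^d\,\|\mathsf T_k\|_{HS}^2\to(2\pi)^d\operatorname{vol}\Sigma .$$
The inequality $|\operatorname{tr}\mathsf T_k|^2\le\operatorname{rank}(\mathsf T_k)\,\|\mathsf T_k\|_{HS}^2$ finishes the proof. ∎

## 6. Nondegeneracy

The critical set of $f$ on $X$ is the fixed locus of an algebraic $\mathbb C^*$-action. So $f$ has finitely many critical values on $X$.

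**Lemma 6.1.** *Let $C$ be an integer larger than all these critical values. As $k\to\infty$ through the multiples of a suitable integer,*
$$\dim F_{kC}M_k\le(k/2\pi)^d\,v(C)+o(k^d).$$

*Proof.* Let $\bar X$ be the symplectic cut [Le], that is, the Kähler quotient of $X\times\mathbb C$ by the diagonal circle at the level $f(x)+\frac12|\zeta|^2=C$. It is a compact Kähler orbifold. As a complex space it contains $X$ as the dense open set $\{\zeta\ne0\}$. The components corresponding to $X^+$ have total volume $v(C)$.

Let $\mathcal A$ be the rational line bundle on $\bar X$ given by the $L$-invariant sections of $\mathcal L_\gamma$ that are homogeneous of degree $C$ in $(z,\zeta)$. Let $\bar{\mathcal S}$ be the sheaf obtained in the same way from $\mathcal L_\Lambda$ in degree $0$. It has rank one on the components corresponding to $X^+$ and is zero on the others.

The two Kähler forms on $Y$ have the same $(K\times S^1)$-equivariant class, since $Y$ retracts onto the orbit $Z$ and their moment maps agree there. This class is $2\pi c_1(\mathcal L_\gamma)$. Hence $2\pi c_1(\mathcal A)$ is the Kähler class of $\bar X$, and $\mathcal A$ is ample by the Kodaira–Baily theorem [Ba]. Asymptotic Riemann–Roch gives
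$$\dim H^0(\bar X,\bar{\mathcal S}\otimes\mathcal A^k)=(k/2\pi)^d\,v(C)+o(k^d).$$
By (5.1), the map $(s_n)\mapsto\sum s_n\zeta^{kC-n}$ embeds $\bigoplus_{n\le kC}\operatorname{gr}_nM_k$ in this space of sections. ∎

Let $R\subset M$ and $R_k\subset M_k$ be the radicals of $Q$ and $Q_k$. For $C$ and $k$ as in Lemma 6.1, that lemma and Proposition 5.1 give
$$\dim(R_k\cap F_{kC}M_k)=o(k^d).\tag{6.1}$$

**Lemma 6.2.** *Let $D:\mathcal L_{\lambda-\rho}\to\mathcal L_{\lambda_k-\rho}$ be an $H$-invariant algebraic differential operator on $\mathcal B$. The induced map $M\to M_k$ sends $R$ into $R_k$.*

*Proof.* The $K$-translates of $D$ span a finite-dimensional space. So only finitely many $K$-types of $V$ map nontrivially to a given $K$-type of $V_k$. Hence $D:V\to V_k$ has an adjoint $D^*:V_k\to V$.

For $u\in V$ and $u'\in V_k$, the functions $\langle\Pi_k(h)Du,u'\rangle$ and $\langle\Pi(h)u,D^*u'\rangle$ are analytic on the connected group $H$. They have the same derivatives at the identity, because $D$ commutes with $\mathfrak h$. So they coincide, and $Q_k(Du,u')=Q(u,D^*u')$. ∎

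**Lemma 6.3.** *Let $N'$ be a component of $N^{ss}$. For some $k_0$, there are sections $a_0,\dots,a_d\in H^0(T^*\mathcal B,\mathcal L_{k_0\gamma})^H$, each homogeneous along the fibres, such that $a_0|_{N'}\ne0$ and $a_1/a_0,\dots,a_d/a_0$ are algebraically independent on $N'$.*

*Proof.* Since $\gamma$ is generic, the closed orbits in $N^{ss}$ have finite stabilisers. Hence all orbits in $N^{ss}$ are closed. By Lemma 3.1, every $y\in N^{ss}$ is $H_{\mathbb C}$-stable in $T^*\mathcal B$.

The involution $\iota$ acts on $\mathfrak h_{\mathbb C}y$ by $\theta$, so $\mathfrak h_{\mathbb C}y\cap T_yY=\mathfrak l_{\mathbb C}y$. Thus an $H_{\mathbb C}$-orbit meets $N^{ss}$ in finitely many $L_{\mathbb C}$-orbits. It follows that the morphism
$$X\to T^*\mathcal B/\!/H_{\mathbb C}=\operatorname{Proj}\bigoplus_kH^0(T^*\mathcal B,\mathcal L_{k\gamma})^H$$
has finite fibres. So the image of $N'$ has dimension $d$.

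For suitable $k_0$, the ratios of invariant sections of $\mathcal L_{k_0\gamma}$ generate the function field of this image. These sections are spanned by homogeneous ones, from which we can choose the $a_i$. ∎

*Proof of Theorem 2.1(3).* Suppose that $0\ne u\in R$, and let $n_0$ be its filtration degree. By part (2), its symbol is a nonzero section $s\in H^0(N^{ss},\mathcal L_\Lambda)^L$. Choose a component $N'$ on which $s\neq0$. Choose $a_0,\dots,a_d$ as in Lemma 6.3, with fibre degrees at most $n_1$.

Let $k=jk_0$. Since $H^1(T^*\mathcal B,\mathcal L_{k\gamma})=0$, every monomial $a^I$ of degree $j$ in the $a_i$ is the symbol of a differential operator
$$D_I:\mathcal L_{\lambda-\rho}\to\mathcal L_{\lambda_k-\rho}$$
of order at most $jn_1$. Averaging over the compact form of $H$ makes $D_I$ invariant.

By Lemma 6.2, $D_Iu\in R_k\cap F_{n_0+jn_1}M_k$. Under (5.1), the symbols of these vectors are the sections $a^Is$, which are linearly independent on $N'$. So for an integer $C>n_1/k_0$ and large $j$,
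$$\dim(R_k\cap F_{kC}M_k)\ge\binom{j+d}{d}\ge\frac{k^d}{d!\,k_0^d}.$$
For large $C$ this contradicts (6.1), also when $d=0$. Hence $R=0$. ∎

## 7. The branching theorems

Take $G=G_1\times H$ with $H$ embedded diagonally, and $\Pi=\pi\boxtimes\bar\sigma$. Then $\mathcal O_\lambda=\mathcal O_\pi\times(-\mathcal O_\sigma)$. So $(\mathcal O_\lambda\cap\mathfrak h^\perp)/H$ is the space $X$ of the introduction.

**Lemma 7.1.** *The rank of $Q$ on $V$ is $m(\pi,\sigma)$.*

*Proof.* Let $J_i:\sigma\to\pi$ be isometric $H$-embeddings with orthogonal images that span the $\sigma$-isotypic subspace. Let $\pi'$ be the complementary subrepresentation.

For $u,u'\in\pi_{K_1}$, the coefficient $\langle\pi(h)u,u'\rangle$ lies in $L^2(H)$. This follows as in (2.3), because $|\mathfrak g_1|_\beta>|\mathfrak h|_\beta$ for $\beta\neq0$. Its isotypic part $\sum_i\langle\sigma(h)J_i^*u,J_i^*u'\rangle$ converges in $L^2(H)$ by Schur orthogonality.

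The remainder is a square-integrable coefficient of $\pi'$. The polar decomposition of the closed operator that sends a vector to its matrix coefficient shows that this remainder lies in a subrepresentation of $L^2(H)$ orthogonal to the coefficients of $\sigma$. With $d_\sigma$ the formal degree, Schur orthogonality now gives
$$Q(u\otimes\bar w,\,u'\otimes\bar w')=d_\sigma^{-1}\sum_i\langle u,J_iw\rangle\,\overline{\langle u',J_iw'\rangle}.$$

So $d_\sigma Q$ is the pullback of the $\ell^2$ inner product under the map $u\otimes\bar w\mapsto(\langle u,J_iw\rangle)_i$. This map has dense image, because an intertwiner $J$ with $\langle u,Jw\rangle=0$ for all $u,w$ is zero. ∎

By Theorem 2.1(3), we conclude that
$$m(\pi,\sigma)=\dim M.\tag{7.1}$$

*Proof of Theorem A.* Apply Theorem 2.1 with $\gamma=\lambda$, together with (7.1). The variety $X$ is normal because $N^{ss}$ is smooth.

The group $L$ acts trivially on $\det\mathfrak s$ and $\det\mathfrak l$. So in the regular case, (2.4) and adjunction give $\mathcal S^2=\mathcal L_{2\lambda}\otimes K_X$ as orbifold line bundles. Thus $\mathcal S$ is the prequantum bundle twisted by half-forms. Its Dolbeault–Dirac operator is the $\mathrm{Spin}^c$ Dirac operator with determinant line bundle $\mathcal L_{2\lambda}$. For compact $X$, its index is $\chi(X,\mathcal S)=\dim H^0(X,\mathcal S)$. ∎

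*Proof of the Corollary.* If $X$ is empty, then $H^0(X,\mathcal S)=0$. Each component of $X$ is irreducible and projective over an affine variety, and $\mathcal S$ is torsion-free. A compact component has a finite-dimensional space of sections. A noncompact component carries a nonconstant regular function, so its space of sections is either zero or infinite-dimensional. ∎

*Proof of Theorem B.* Since $\sigma_L$ is the $L$-finite dual of $\bar\sigma_L$, we have
$$\operatorname{Ext}^i_{\mathfrak h,L}(\pi_{K_1},\sigma_L)=H_i(\mathfrak h,L;V)^*.$$
This vanishes for $i>0$ by Theorem 2.1(2). Restriction gives injections
$$\operatorname{Hom}_H(\pi,\sigma)\hookrightarrow\operatorname{Hom}_H(\pi^\infty,\sigma^\infty)\hookrightarrow\operatorname{Hom}_{\mathfrak h,L}(\pi_{K_1},\sigma_L)=M^*.$$
By (7.1), the two outer spaces either have the same finite dimension or are both infinite-dimensional. ∎

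*Proof of Theorem C.* By (2.5), (2.6) and the Borel–Weil–Bott theorem, the graded character of $\operatorname{gr}V$ is $\chi_q^\pi\boxtimes\overline{\chi_q^\sigma}$. So the integral is the graded Euler characteristic of the left side of (3.2). By Theorem 2.1(2), it equals $\sum_nq^n\dim\operatorname{gr}_nM$. Let $q\uparrow1$ and use (7.1). ∎

**Example.** Let $G_1=U(a,b)$ and $H=U(a-1,b)$. The fibre of $p|_{\mathcal O_\pi}$ over a diagonal element of $\mathcal O_\sigma$ consists of bordered diagonal matrices with prescribed eigenvalues. The eigenvalues determine the corner entry and the absolute values of the border entries. The border entries are nonzero, because the entries of the two Harish-Chandra parameters lie in different cosets of $\mathbb Z$ in $\frac12\mathbb Z$.

So $X$ is either empty or a single point with trivial stabiliser. Theorem A gives $m(\pi,\sigma)=1$ if $\mathcal O_\sigma\subset p(\mathcal O_\pi)$, and $m(\pi,\sigma)=0$ otherwise. These are the multiplicities that He [He] determined by theta correspondence in his proof of the Gan–Gross–Prasad conjecture for discrete series of $U(a,b)$.
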